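# Energy barriers for the directed polymer and the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study heat-bath dynamics for the continuum directed random polymer of length $n$. We prove that the logarithms of the relaxation time and of the mixing time, on the scale $n^{1/3}$, converge to an explicit min–max functional of the directed landscape. In particular, the barrier exponent is $1/3$, as proposed by Huse and Henley, with no logarithmic correction. We obtain the corresponding limit for every low-lying eigenvalue, count the metastable states, and show that the polymer released from an extreme position has a scaling limit in logarithmic time. The proof adapts the scale-by-scale local comparisons of Bhatia [Bha26] to Poincaré inequalities.

## 1. Introduction

A directed polymer is an elastic line attracted to the favourable regions of a random potential. For the continuum polymer of [AKQ14], the equilibrium picture is well understood. The free energy of a line of length $n$ fluctuates on the scale $n^{1/3}$, the line wanders on the scale $n^{2/3}$, and the rescaled free energies converge [Wu23] to the directed landscape of [DOV22].

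Much less is known about the approach to equilibrium. A line that moves by local updates must pass through unfavourable configurations on its way from one good position to another. Its relaxation time is therefore expected to be of the form $\exp(n^\psi)$, and $\psi$ is called the *barrier exponent*. Static exponents do not determine $\psi$, because a barrier is a min–max over entire sequences of microscopic configurations. Both $\psi=1/3$ and $\psi=1/2$ have been conjectured.

In this paper we prove that $\psi=1/3$ and that the rescaled barriers converge. The limit is described by the local optimisers of path length in the directed landscape. Each has a depth, and these depths give the exponential rates of the slow modes of the dynamics.

The method comes from a different dynamical problem. Bhatia [Bha26], refining Ganguly and Hammond [GH24], removed a subpolynomial loss from the stability theorem for geodesics in an evolving environment. He compares each excursion at its own scale through three passage values, on one event covering all endpoints and all scales. The perturbation matters less at finer scales, so the errors can be summed. Here the environment is frozen and the path moves, but the same scheme shows that all scales below $2^{-k}n$ together change a barrier by only $O(k2^{-k/3}n^{1/3})$.

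We do not answer the following questions.

1. For a general initial path, we determine when the line leaves a metastable state, but not which state it enters next. Is that choice a function of the landscape, as it is for extreme initial paths?
2. Does the same limit arise from lattice polymers under corner flips?
3. Can the logarithm in Theorem 3 be removed?

### 1.1. Barriers and activated dynamics

Huse and Henley [HH85] assumed that barriers scale like free-energy fluctuations. This gives $\psi=1/3$, and it predicts that by time $\tau$ the line has equilibrated on the length $(\log\tau)^3$. The assumption is basic to the physical theory of pinned lines; see [FH91] and the discussion in [CGL00].

Mikheev, Drossel and Kardar [MDK95, DK95] supported it at zero temperature. By analytic arguments combined with simulation, they found upper and lower bounds that agree up to logarithmic factors. Their upper bound moves the line by repeated bisection, and so does ours. Monthus and Garel [MG08] conjectured instead that $\psi=1/2$ for every local dynamics, while the simulations in [NP09] favour $1/3$.

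In the mathematical literature, metastability has been studied for polymers without bulk disorder [CLMST12], and the static geometry of near ground states is treated in [GH23]. For a fixed potential in finite dimensions, the relation between the spectral gap and the depth of wells is classical [HKS89]. Its analogue for the small eigenvalues of Sinai's walk is in [BF08]. In our setting the dimension grows and there are traps at every scale.

### 1.2. The model

Let $Z(a,x;b,y)$, $a<b$, be the fundamental solution of the stochastic heat equation $\partial_bZ=\frac12\partial_y^2Z+Z\dot{\mathcal W}$, where $\dot{\mathcal W}$ is white noise. We call $a,b$ *rows*. The positions of the polymer from $(0,0)$ to $(n,0)$ on the integer rows have the law
$$
Q(du)=\frac1{Z(0,0;n,0)}\prod_{i=1}^nZ(i-1,u_{i-1};i,u_i)\,du_1\cdots du_{n-1},\qquad u_0=u_n=0 .
$$

In the *heat-bath dynamics*, each interior coordinate is resampled at rate one from its conditional law. Let $P_i$ be conditional expectation given all coordinates except $u_i$. The generator is $\mathcal G=\sum_i(P_i-I)$, and the Dirichlet form is
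$$
\mathcal E(g)=\sum_iQ[(g-P_ig)^2]=\tfrac12\sum_i\mathbb E\big(g(u)-g(u^{(i)})\big)^2 .
$$
Here $u\sim Q$, and $u^{(i)}$ is $u$ with its $i$th coordinate resampled.

Let $0=\lambda_0\le\lambda_1\le\cdots$ be the min–max values of $-\mathcal G$ on $L^2(Q)$. The relaxation time is $1/\lambda_1$. The mixing time $\tau_{\rm mix}$ is the first time at which the total variation distance to $Q$ is at most $1/4$ from every start in $[-n,n]^{n-1}$.

External inputs are stated as (I1)–(I7) in the appendix. By the total positivity in (I1), the law of an update is stochastically increasing in the two neighbouring values. Chains with ordered initial and boundary values can therefore be coupled to stay ordered.

### 1.3. The scaling limit

Put $\beta=2^{-1/3}n^{1/3}$ and $\sigma=2^{1/3}n^{2/3}$. By [Wu23],
$$
\mathcal L_n(t,x;t',y)=\beta^{-1}\Big(\log Z(nt,\sigma x;nt',\sigma y)+\tfrac{n(t'-t)}{24}\Big)
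$$
converges in law, locally uniformly, to the directed landscape $\mathcal L(t,x;t',y)$. We couple the environments so that this convergence is almost sure.

Let $\mathcal P$ be the space of continuous $\gamma:[0,1]\to\mathbb R$ with $\gamma(0)=\gamma(1)=0$, with the uniform norm. Let $\pi_k\gamma=(\gamma(j2^{-k}))_{0<j<2^k}$ be the *skeleton* of $\gamma$. With $x_0=x_{2^k}=0$, define
$$
V_k(x)=\mathcal L(0,0;1,0)-\sum_{j=1}^{2^k}\mathcal L\big((j-1)2^{-k},x_{j-1};j2^{-k},x_j\big),\qquad E(\gamma)=\sup_kV_k(\pi_k\gamma).
$$
The *energy* $E(\gamma)$ is the amount by which the length of $\gamma$ falls short of that of the geodesic $\Gamma$. For a local minimiser $\gamma$ of $E$ with finite energy, define its *depth* by
$$
D(\gamma)=\sup\Big\{\inf_{\partial O}E-E(\gamma):\ O\ni\gamma\text{ open},\ E\ge E(\gamma)\text{ on }O\Big\}.
$$
This is the extra energy needed to deform $\gamma$ into a better path. Set $D=0$ for all other paths, and note that $D(\Gamma)=\infty$. Finally, let
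$$
\mathcal S_s=\{\gamma:D(\gamma)>s\},\qquad D_j=\sup\{s>0:|\mathcal S_s|\ge j+1\}.
$$

**Theorem 1 (Convergence of the barriers).** *Almost surely, $\mathcal S_s$ is finite for every $s>0$, and $0<D_j<\infty$ for every $j\ge1$. For each $j\ge1$, in probability,*
$$
\beta^{-1}\log(1/\lambda_j)\to D_j,\qquad \beta^{-1}\log\tau_{\rm mix}\to D_1 .
$$

We identify a configuration $u$ with the linearly interpolated path $t\mapsto u_{nt}/\sigma$. Let $X_n(s)$ be this path at dynamical time $e^{\beta s}$, and let $\gamma_n(s)$ be a nearest element of $\mathcal S_s$. Call $s>0$ *regular* if almost surely it is none of the $D_j$. All but countably many $s$ are regular.

**Theorem 2 (Dynamics in logarithmic time).** *Start from deterministic configurations in $[-n,n]^{n-1}$, and let $s<s'$ be regular.*

*(a) We have $\|X_n(s)-\gamma_n(s)\|\to0$ in probability, and $\mathbb P\big(\gamma_n(s)\in\mathcal S_{s'},\ \gamma_n(s')\ne\gamma_n(s)\big)\to0$.*

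*(b) Almost surely, $\mathcal S_s$ has a pointwise largest element $\Gamma_s^+$ and a pointwise smallest element $\Gamma_s^-$. If all interior coordinates start at $\pm n$, then $X_n(s)\to\Gamma^\pm_s$ in probability.*

*(c) If the initial paths converge to $\phi\in\mathcal P$, then $\lim_{s\downarrow0}\limsup_n\mathbb P(\|X_n(s)-\phi\|>\varepsilon)=0$ for every $\varepsilon>0$.*

The limit in (b) depends on the landscape alone; no thermal randomness survives.

**Theorem 3 (Number of metastable states).** *There is a constant $C$ such that, almost surely, $\log|\mathcal S_s|\le Cs^{-3}\log^4(1/s)$ for all small $s$. Moreover,*
$$
\lim_{c\downarrow0}\limsup_{s\downarrow0}\mathbb P\big(\log|\mathcal S_s|<cs^{-3}\big)=0 .
$$

At time $\tau=e^{\beta s}$ we have $s^{-3}\asymp n/(\log\tau)^3$. Up to the logarithm in $s$, there is thus one frozen choice per length $(\log\tau)^3$, as the Huse–Henley picture predicts.

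### 1.4. Relaxation without a logarithmic loss

The main input is the following estimate, in the local form given in Proposition 14.

**Theorem 4.** *There are $c,C>0$ such that $\mathbb P\big(1/\lambda_1>e^{rn^{1/3}}\big)\le Ce^{-cr}$ for all $n\ge2$ and $r>0$.*

### 1.5. Outline of the proof

There are three steps.

1. *Control all scales on one event.* For a piece of length $h=2^{-j}n$, we allow free-energy fluctuations of order $(R+j)h^{1/3}$. The term $j$ pays for the number of endpoint boxes, and the allowances still sum to $O(Rn^{1/3})$.

2. *Bound the relaxation time by bisection.* Moving the centre of a piece costs one allowance at the scale of that piece. This argument fails for configurations far from the chord, where the environment contains arbitrarily deep traps. Such a configuration, however, is sharply bent at some much finer scale, and it can be straightened there cheaply.

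3. *Pass to a finite skeleton.* Given $2^k-1$ equally spaced coordinates, the rest of the line relaxes in time $\exp(Ck2^{-k/3}\beta)$. Up to this error, the skeleton behaves like a particle in the potential $V_k$ at inverse temperature $\beta$. We let $n\to\infty$ and then $k\to\infty$.

The second step also uses two standard devices: decomposition of a Markov chain into a projection and restrictions [JSTV04], and the combination of a local Poincaré inequality with a drift estimate [BBCG08].

### 1.6. Scales and parameters

We write $\lg=\log_2$. Constants $c,C$ may change from line to line. The absolute constants $A,T,R_0,C_1,C_2$ are chosen large, in this order.

Let $p=\lceil\lg n\rceil$. For $0\le k\le p$, put
$$
h_k=2^{p-k},\qquad G_k=\{\lfloor jn2^{-k}\rfloor:0\le j\le2^k\}.
$$
These grids are nested, and $G_p$ contains every integer row. A *cell* of level $k$ is an interval between consecutive points of $G_k$. Its length lies in $[h_k/2,h_k]$.

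A *block* of level $k$ is a union of two adjacent cells of level $k$. Their common point is its *centre*. Thus $[0,n]$ is the block of level $1$, and a cell of level $k$ is a block of level $k+1$ unless it has length one.

For a block $B$ with given boundary values, let $Q_B$ be the law of its interior coordinates and $\mathcal E_B$ the corresponding Dirichlet form. Its *Poincaré constant* is the least $K$ with $\operatorname{Var}_{Q_B}\le K\mathcal E_B$. Its *chord* is the affine function with the given boundary values.

With $\mathsf p$ the heat kernel, the centred free energy is
$$
F(a,x;b,y)=\log\frac{Z(a,x;b,y)}{\mathsf p_{b-a}(y-x)}+\frac{b-a}{24}.
$$
A block of level $k$ with chord $\chi$ is *$R$-good* if, for every $j\ge0$, every cell $[a,b]$ of level $k+j$ inside it, and all $x,y\in\mathbb R$,
$$
|F(a,x;b,y)|\le Ah_{k+j}^{1/3}\Big(R+j+\lg\Big(1+\frac{|x-\chi(a)|\vee|y-\chi(b)|}{h_k^{2/3}}\Big)\Big).\tag{1}
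$$
The environment is *$R$-good* if $[0,n]$ with zero boundary values is $R$-good. By Lemma 9, this fails with probability at most $C2^{-10R}$. We also set
$$
\eta_k=C_2k2^{-k/3},\qquad \mathcal K=[-2^{4k},2^{4k}]^{2^k-1},\qquad \mathcal K^+=[-2^{7k},2^{7k}]^{2^k-1}.
$$

**Organisation.** Section 2 relates depths to skeletons. Section 3 proves Theorems 1 and 2 assuming a reduction to the skeleton, and Section 4 proves Theorem 3. Sections 5 and 6 establish the local estimates and Theorem 4. Section 7 proves the reduction.

## 2. Valleys of the directed landscape

For $r>0$, let the *valley* $W_r(x)$ be the component of $\{V_k<V_k(x)+r\}$ containing $x$. Call $x$ *$r$-deep* if it minimises $V_k$ on $W_r(x)$. Let $\iota_kx$ be a concatenation of geodesics with skeleton $x$, so that $E(\iota_kx)=V_k(x)$.

**Lemma 5.** *Almost surely, the following hold.*

*(a) The sublevel sets of $E$ and of each $V_k$ are compact. For all large $k$, we have $W_r(x)\subset\mathcal K^+$ whenever $x\in\mathcal K$ and $r\le2^k$.*

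*(b) Distinct local minimisers of $V_k$ have distinct values. Hence $V_k$ has a unique minimiser on each valley, and the valleys $W_r(y)$ of distinct $r$-deep points are disjoint.*

*Proof.* (a) The function $E$ is lower semicontinuous. By (I4) and the reverse triangle inequality, $E(\gamma)\ge4\gamma(t)^2-C\log^2(2+|\gamma(t)|)$ for dyadic $t$, with a random $C$. A sublevel set is therefore bounded. Splitting at two dyadic times then gives $|\gamma(t)-\gamma(t')|^2\le C'|t-t'|$ on it, so it is compact.

Similarly, $V_k(x)\ge4|x|_\infty^2-C2^k\log^2(2+|x|_\infty)$, while $V_k\le2^{10k+3}$ on $\mathcal K$ for large $k$. This gives the other claims.

(b) Let $v$ be a continuous function. Suppose that $v(x)-\theta\cdot x$ has two local minimisers with the same value. Then its minimum over some union $U$ of two closed rational balls is attained twice. Thus the concave function $\theta\mapsto\min_{x\in U}(v(x)-\theta\cdot x)$ is not differentiable at $\theta$. This happens only for a Lebesgue-null set of $\theta$.

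By (I4), $V_k$ is, up to an additive constant, a positive definite quadratic form plus a stationary field. Completing the square shows that $V_k(x)-\theta\cdot x$ has the law of a translate of $V_k$, again up to an additive constant. The probability of a tie thus does not depend on $\theta$, and it vanishes by Fubini's theorem.

Finally, if the valleys of two $r$-deep points met, the valley of the higher point would contain the lower point. ∎

**Lemma 6.** *(a) If $y$ is $r$-deep for $V_k$, then $D(\iota_ky)\ge r$. (b) If $D(\gamma)>r$, then $\pi_k\gamma$ is $r$-deep for all large $k$.*

*Proof.* For (a), take $O=\pi_k^{-1}W_r(y)$ and use $E\ge V_k\circ\pi_k$.

For (b), choose an open $O\ni\gamma$ with $E\ge E(\gamma)$ on $O$ and $\inf_{\partial O}E>E(\gamma)+r$. Suppose that $\pi_k\gamma$ is not $r$-deep. Then a curve in $\{V_k<E(\gamma)+r\}$ joins it to a point where $V_k<E(\gamma)$.

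Discretise this curve with steps at most $1/k$. Lift its first point to $\gamma$ and the other points by $\iota_k$. This gives a sequence of paths in the compact set $\{E\le E(\gamma)+r\}$ that starts in $O$ and ends outside $O$. By equicontinuity, consecutive paths are at distance $o(1)$ as $k\to\infty$.

If this occurred for infinitely many $k$, compactness would give a point of $\partial O$ with $E\le E(\gamma)+r$, a contradiction. ∎

## 3. Convergence of the spectrum and of the dynamics

To prove convergence in probability, it suffices to argue as follows. Fix $R\ge R_0$ and a typical realisation of the environments, and let $n\to\infty$ through those values for which the environment is $R$-good. By Fatou's lemma, there is almost surely some $R$ for which this sequence is infinite. We adopt this convention here and in Section 7.

For fixed $k$, let $\mathbf x=(u_i/\sigma)_{i\in G_k\setminus\{0,n\}}$, and let $\bar g(\mathbf x)=Q[g\mid\mathbf x]$. We write $V=V_k$, and identify a set of skeletons with the corresponding event. The Chapman–Kolmogorov equation and the convergence $\mathcal L_n\to\mathcal L$ show that $\mathbf x$ has density
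$$
\exp\{-\beta(V(x)+o(1))\},\quad\text{locally uniformly in }x.\tag{2}
$$

**Proposition 7 (Reduction to the skeleton).** *Let $k$ be large in terms of $R$. The following hold as $n\to\infty$, uniformly in $g\in L^2(Q)$.*

*(i) $Q[g^2;\mathcal K^c]\le e^{\beta\eta_k}\mathcal E(g)+o(1)Q[g^2]$.*

*(ii) $Q[(g-\bar g)^2;\mathcal K^+]\le e^{\beta\eta_k}\mathcal E(g)$.*

*(iii) For a fixed closed axis-parallel cube $\mathcal C\subset\mathcal K^+$, with $\bar g_{\mathcal C}$ the Lebesgue average of $\bar g$ on $\mathcal C$,*
$$
\int_{\mathcal C}(\bar g-\bar g_{\mathcal C})^2\,dx\le e^{\beta(\max_{\mathcal C}V+\eta_k)}\mathcal E(g).
$$

*(iv) Given $\mathbf x\in\mathcal K^+$, the path is within $\eta_k$ of the linear interpolation of $\mathbf x$ with probability $1-o(1)$, uniformly in $\mathbf x$.*

*(v) For a fixed bounded open set $W$,*
$$
\mathcal E(\mathbf 1_W)/Q(W)\le\exp\{-\beta(\min_{\partial W}V-\inf_WV-o(1))\}.
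$$

*(vi) From any start in $[-n,n]^{n-1}$, the law at time $n$ is within $o(1)$ in total variation of a law with $Q$-density at most $\exp(n^8)$.*

*Parts (iv) and (v) remain true, with the corresponding $V$, if both boundary values are $a\sigma$ for a fixed $|a|\le1$.*

We prove this in Section 7. Observe that $\|e^{\tau\mathcal G}\mathbf 1_W-\mathbf 1_W\|_1\le\tau\|\mathcal G\mathbf 1_W\|_1\le2\tau\mathcal E(\mathbf 1_W)$. Part (v) therefore implies that
$$
Q(\cdot\mid W)\text{ changes by }o(1)\text{ in total variation up to time }e^{\beta s},\ \text{ if }s<\min_{\partial W}V-\inf_WV.\tag{3}
$$

The next proposition says that a slowly varying function is nearly a combination of indicators of deep valleys.

**Proposition 8.** *Let $k$ be large and $0<r\le2^k$. There is a finite set $M\subset\mathcal K^+$ of $r$-deep points, independent of $n$, with the following property. If $\Pi$ is the orthogonal projection onto the span of $\{\mathbf 1_{W_r(y)}:y\in M\}$, then, uniformly in $g$,*
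$$
Q[(g-\Pi g)^2]\le e^{\beta(r+2\eta_k)}\mathcal E(g)+o(1)Q[g^2].
$$

*Proof.* Let $y(x)$ be the minimiser of $V$ on $W_r(x)$. Since $W_r(y(x))\subset W_r(x)$, the point $y(x)$ is $r$-deep. Choose a closed cube $\mathcal C(x)\subset W_r(x)$, centred at $x$, on which $V$ oscillates by at most $\eta_k/2$. If $y(x)\ne x$, require also that $V>V(y(x))$ on $\mathcal C(x)$.

Cover $\mathcal K$ by finitely many such cubes with centres $x_a\in\mathcal K$. Let $M=\{y(x_a)\}$, and add the points of $M$ to the list of centres. All the valleys involved lie in $\mathcal K^+$ by Lemma 5. For $y\in M$, put $c_y=\bar g_{\mathcal C(y)}$.

Fix a centre $x$, and write $y=y(x)$. Join $\mathcal C(x)$ to $\mathcal C(y)$ by a finite chain of cubes in $W_r(x)$ whose consecutive interiors overlap. Applying (iii) along this chain gives
$$
\int_{\mathcal C(x)}(\bar g-c_y)^2\le Ce^{\beta(V(x)+r+\eta_k)}\mathcal E(g),
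$$
with $C$ independent of $n$. By (2) and (ii), for large $n$,
$$
Q[(g-c_y)^2;\mathcal C(x)]\le\Delta:=e^{\beta(r+7\eta_k/4)}\mathcal E(g).\tag{4}
$$

Taking $x=y$ shows that $c_y^2Q(\mathcal C(y))\le2Q[g^2]+2\Delta$. If $x\ne y$, then $Q(\mathcal C(x))=o(Q(\mathcal C(y)))$ by (2), and hence
$$
Q[g^2;\mathcal C(x)]\le3\Delta+o(1)Q[g^2].
$$
Together with (4) and (i), this bounds the squared distance from $g$ to $\sum_{y\in M}c_y\mathbf 1_{\mathcal C(y)}$ by $C\Delta+o(1)Q[g^2]$.

Finally, $Q(W_r(y)\setminus\mathcal C(y))=o(Q(\mathcal C(y)))$, because $y$ is the unique minimiser on its valley. We may therefore replace $\mathcal C(y)$ by $W_r(y)$ in the approximating function. ∎

*Proof of Theorem 1, except for the mixing time.* Suppose that $r<D_j$. By Lemmas 5 and 6, for large $k$ there are $j+1$ distinct $r$-deep points, and their valleys are disjoint. Testing on the span of their indicators and using (v) gives
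$$
\lambda_j\le e^{-\beta(r-o(1))}.\tag{5}
$$

For any $r>0$ and large $k$, Proposition 8 applied on the kernel of $\Pi$ gives
$$
\lambda_{|M|}\ge\tfrac12e^{-\beta(r+2\eta_k)}.\tag{6}
$$
If $r>D_j$, then $|M|\le j$ by Lemma 6(a). Letting $k\to\infty$ proves that $\beta^{-1}\log(1/\lambda_j)\to D_j$.

Comparing (5) with (6) also gives $D_{|M|}\le r+2\eta_k$, and so
$$
|\mathcal S_{r+2\eta_k}|\le|M|<\infty .\tag{7}
$$
Thus each $\mathcal S_s$ is finite. Proposition 14 gives $D_1\le CR$.

Lastly, $V_1$ is locally Brownian by (I5), so it has infinitely many local minimisers. Each is strict by Lemma 5(b), and hence is $r$-deep for some $r>0$. By Lemma 6(a), every $D_j$ is positive. ∎

*Proof of Theorem 2.* (a) Let $s$ be none of the $D_j$. Choose $r<s<r'$ so that no depth lies in $[r,r']$, and let $\varepsilon>0$. Take $k$ so large that the following hold.

- We have $r+2\eta_k<s$ and $\eta_k<\varepsilon/3$.
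- The skeletons $\pi_k\gamma$, $\gamma\in\mathcal S_s$, are distinct and $r'$-deep.
- Each $\gamma\in\mathcal S_s$ is within $\varepsilon/3$ of the linear interpolation of its skeleton.

By Lemma 6(a), these skeletons are the only $r$-deep points. Put $Q_\gamma=Q(\cdot\mid W_r(\pi_k\gamma))$. By (2) and (iv), $Q_\gamma$ is concentrated within $\varepsilon$ of $\gamma$. By (2), it is also within $o(1)$ of $Q(\cdot\mid W_{r'}(\pi_k\gamma))$. Hence (3) shows that it is nearly invariant up to time $e^{\beta s}$.

By (vi), we may assume that the density $f_\tau$ of the chain at time $\tau$ satisfies $f_n\le\exp(n^8)$. The standard entropy inequality
$$
\frac d{d\tau}Q[f_\tau\log f_\tau]\le-4\mathcal E\big(\sqrt{f_\tau}\big)
$$
then gives a time $\tau\in[n,e^{\beta s}]$ at which $g=\sqrt{f_\tau}$ satisfies $\mathcal E(g)\le n^8e^{-\beta s}$.

Proposition 8 shows that $\|f_\tau-(\Pi g)^2\|_1=o(1)$. The law at time $\tau$ is thus within $o(1)$ of a mixture of the $Q_\gamma$, and by near invariance so is the law at time $e^{\beta s}$. This proves the first claim.

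If $D(\gamma)>s'$, we may enlarge $k$ so that $\pi_k\gamma$ is $r''$-deep for some $r''>s'$. Then $Q_\gamma$ is nearly invariant up to time $e^{\beta s'}$. The Markov property gives the second claim.

(b) With probability $1-o(1)$, the configuration equal to $n$ dominates a sample from $Q_\gamma$. By monotonicity and near invariance, with probability $1-o(1)$ we have $X_n(s)\ge\gamma-\varepsilon$ for every $\gamma\in\mathcal S_s$. By (a), it follows that $\gamma_n(s)\ge\gamma-2\varepsilon$.

Since $\mathcal S_s$ is finite, for small $\varepsilon$ this forces $\gamma_n(s)\ge\gamma$ for every $\gamma\in\mathcal S_s$. So a largest element exists, and $\gamma_n(s)$ equals it. The start from $-n$ is symmetric.

(c) Let $\varepsilon<1/2$, and consider the chain with both boundary values $2\varepsilon\sigma$. Choose a deterministic large $k$, and let $x^0$ be the skeleton of $\phi+2\varepsilon$.

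By (I6), all geodesics across a given dyadic slab with endpoints near those prescribed by $x^0$ share a point. Near $x^0$, the function $V$ is therefore a sum of functions of single coordinates. Each of these is locally Brownian by (I5). Thus, arbitrarily near $x^0$, there is an open box $W$ with
$$
\varrho:=\min_{\partial W}V-\inf_WV>0 .
$$

By (iv), the Gibbs measure conditioned on $W$ is concentrated between $\phi+\varepsilon$ and $\phi+3\varepsilon$. By (3) and monotonicity, $X_n(s)\le\phi+3\varepsilon$ with probability $1-o(1)$ whenever $s<\varrho$. The lower bound is symmetric. Now let $s\downarrow0$, and then $R\to\infty$. ∎

*Proof of the mixing-time assertion in Theorem 1.* Part (vi) and the spectral gap give $\tau_{\rm mix}\le n+2n^8/\lambda_1$ for large $n$.

Conversely, let $s<D_1$ be none of the depths. Then $\Gamma_s^+\ne\Gamma_s^-$. By the proof of (b), the laws at time $e^{\beta s}$ from the two extreme starts are asymptotically singular. Hence $\tau_{\rm mix}\ge e^{\beta s}$. ∎

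## 4. Counting metastable states

*Proof of the upper bound in Theorem 3.* By (I4) and Kolmogorov's criterion, the Hölder-$1/4$ norm of the stationary Airy sheet on a unit square has finite mean. After rescaling, the $2^k$ sheets defining $V_k$ on $\mathcal K^+$ involve at most $C2^{17k}$ unit squares. Markov's inequality and the Borel–Cantelli lemma give, for all large $k$,
$$
|V_k(x)-V_k(x')|\le2^{Ck}|x-x'|_\infty^{1/4},\qquad x,x'\in\mathcal K^+ .
$$

Distinct $\eta_k$-deep points have disjoint valleys, so those in $\mathcal K^+$ are at least $2^{-C'k}$ apart. By (7) with $r=\eta_k$, we get $\log|\mathcal S_{3\eta_k}|\le Ck2^k$. Take the least large $k$ with $3\eta_k\le s$. ∎

*Proof of the lower bound.* We construct many detours from $\Gamma$ that can be taken independently. Let $h=2^{-k}$, and define
$$
\Phi_t(z)=\mathcal L(0,0;1,0)-\mathcal L(0,0;t,z)-\mathcal L(t,z;1,0),\qquad \varphi_t(y)=h^{-1/3}\Phi_t(\Gamma(t)+h^{2/3}y).
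$$
Thus $\Phi_t(z)$ is the least energy of a path through $(t,z)$. Given $0<\delta'<\delta$ and $m,c>0$, call a row $t\in h\mathbb Z\cap[1/3,2/3]$ *useful* if the following hold.

- **(U1)** In each of the slabs $[t-h,t]$ and $[t,t+h]$, every geodesic across the slab with endpoints within $\delta h^{2/3}$ of $\Gamma$ meets $\Gamma$ on the middle row.
- **(U2)** We have $\varphi_{t\pm h}>m$ outside $(-\delta,\delta)$, and $\varphi_t<m/2$ on $[-\delta',\delta']$.
- **(U3)** There are two disjoint open intervals in $[-\delta',\delta']$ on each of which both endpoint values of $\varphi_t$ exceed its infimum by more than $c$.

**Step 1. Most rows are useful.** Given $\theta>0$, we claim that the parameters can be chosen so that, for large $k$, each row is useful with probability at least $1-\theta$.

For (U1), rescale a slab as in (I7). Let $\rho(\mathcal L,x,y)$ be the supremum of the radii $\delta\le1$ for which all geodesics across the unit slab with endpoints within $\delta$ of $(x,y)$ agree on the middle row. This function is measurable in $\mathcal L$ and $1$-Lipschitz in $(x,y)$. By (I6), it is positive at the endpoints of the limiting geodesic in (I7).

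The law of the rescaled slab does not depend on $k$. Lusin's theorem therefore shows that, along any sequence of slabs, $\rho$ evaluated at the rescaled endpoints of $\Gamma$ converges in law to a positive variable. This determines $\delta$.

For (U2) and (U3), the bound in (I4) shows that, with high probability, $\Phi_t\ge1$ outside a fixed compact interval. On that interval, (I5) compares $\varphi_t$ with a multiple of a two-sided Bessel-3 process, uniformly in $t$ and $h$. That process is continuous, has positive infimum outside $(-\delta,\delta)$, and has strict local minima in every interval. We may thus choose $m$, $\delta'$ and $c$ in turn.

**Step 2. The detours do not interact.** Let $\mathcal A$ be the set of useful rows, and let $I_t=\Gamma(t)+h^{2/3}[-\delta',\delta']$.

For $t\in\mathcal A$ and $z\in I_t$, conditions (U2) and (U1) force an optimal path through $(t,z)$ to meet $\Gamma$ on the rows $t\pm h/2$. We may take this path to equal $\Gamma$ outside $[t-h/2,t+h/2]$.

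Let $t<t'$ be consecutive rows of $\mathcal A$, and let $z\in I_t$, $z'\in I_{t'}$. Inserting both detours into $\Gamma$ gives a path of energy less than $mh^{1/3}$. An optimal path through $(t,z)$ and $(t',z')$ therefore also meets $\Gamma$ on the row $t+h/2$. So $\mathcal L(t,z;t',z')$ is a function of $z$ plus a function of $z'$.

Consequently, on $\prod_{t\in\mathcal A}I_t$, the least energy of a path through all the points $(t,z_t)$ is a sum of functions of single coordinates. Varying one coordinate at a time from $\Gamma$ identifies it as $\sum_t\Phi_t(z_t)$.

**Step 3. Counting.** Condition (U3) now gives $2^{|\mathcal A|}$ disjoint open boxes. For each box, let $O$ be the set of paths passing through it. An optimal path in $O$ has depth greater than $ch^{1/3}$.

By Markov's inequality, $|\mathcal A|\ge2^k/8$ with probability at least $1-2\theta$. Take the largest $k$ with $c2^{-k/3}\ge s$. ∎

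## 5. Uniform local free-energy bounds

The next lemma provides our counterpart of the simultaneous stability event in [Bha26, Section 4]. After it, the remaining arguments take place in a fixed environment.

**Lemma 9.** *If $A$ is large enough, then for all $n\ge2$ and $R\ge1$, the environment fails to be $R$-good with probability at most $C2^{-10R}$.*

*Proof.* Write $F(x,y)=F(0,x;\ell,y)$, with $\ell\ge1$ and $x,y\in[0,\ell^{2/3}]$. By total positivity, $F(x,y)-F(0,y)+xy/\ell$ is nondecreasing in $y$. The supremum of $|F|$ on the square is therefore at most $\ell^{1/3}$ plus three times its supremum on the boundary.

By (I1) and (I2), for large $A$, every square of side $\ell^{2/3}$ satisfies
$$
\mathbb P\big(\sup|F|>Ar\ell^{1/3}\big)\le C2^{-10r}.
$$

Tile the endpoint plane by squares of side $h_1^{2/3}$, indexed by $v\in\mathbb Z^2$. There are at most $2^{j+1}$ cells of level $1+j$. For each such cell, a tile is covered by $C2^{4j/3}$ squares at the scale of the cell. The failure probability is thus at most
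$$
C\sum_{j\ge0}\sum_{v\in\mathbb Z^2}2^{7j/3}\,2^{-10(R+j)}(1+|v|_\infty)^{-10}\le C2^{-10R}.\qquad∎
$$

A block of level $k+j$ inside a block $B$ of level $k$ is said to be of *generation* $j$ in $B$.

**Lemma 10 (Heredity).** *Let $B$ be an $R$-good block of level $k$ with chord $\chi$. A block of generation $j$ whose boundary values are within $\rho h_k^{2/3}$ of $\chi$ is $(R+j+\lg(1+\rho))$-good.*

*Proof.* Let $\chi'$ be the chord of the smaller block. On each of its rows,
$$
1+|x-\chi|/h_k^{2/3}\le(1+\rho)\big(1+|x-\chi'|/h_{k+j}^{2/3}\big).
$$
Insert this into (1). ∎

For a block of level $k$ with centre $m$ and chord $\chi$, define its *displacement* by $w=(u_m-\chi(m))/h_k^{2/3}$. The next lemma is a positive-temperature form of the three-value comparison in [GH24, Bha26].

**Lemma 11.** *Let $B$ be an $R$-good block of level $k$, with $R\ge1$ and $h=h_k$. The density $q$ of $u_m$ under $Q_B$ satisfies*
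$$
e^{-h^{1/3}(3w^2+CR)}\le q(u_m)\le e^{-h^{1/3}(w^2/2-CR)}.\tag{8}
$$
*Consequently, if $T$ is large enough,*
$$
Q_B\big(|w|>T\sqrt R\big)\le2^{-10Rh^{1/3}}.\tag{9}
$$

*Proof.* The density is a Gaussian density multiplied by $\exp(F_1+F_2-F_B)$. The Gaussian has mean $\chi(m)$ and variance in $[h/4,h/2]$. The terms $F_1,F_2,F_B$ are the centred free energies of the two cells and of $B$.

By (1), $|F_1+F_2|\le2Ah^{1/3}(R+2|w|)$. Since $e^{F_B}$ is the Gaussian mean of $e^{F_1+F_2}$, it follows that $|F_B|\le CRh^{1/3}$. The inequality $4A|w|\le w^2/2+8A^2$ now gives (8), and integration gives (9). ∎

**Lemma 12 (Moving the centre).** *In the same setting, condition on $u_m$, sample the other coordinates, and then resample $u_m$. At every point within distance $1$ of the old value, the new value has density at least*
$$
\exp\big\{-Ch^{1/3}(R+\lg(1+|w|))-Cw^2h^{-2/3}\big\}.
$$

*Proof.* Put $R'=R+\lg(1+|w|)$ and $J=\lg h$. Let $\chi^*$ be the broken line through the boundary values and $(m,u_m)$. Let $a_j$ be the left neighbour of $m$ in $G_{k+j}$, so that $a_J=m-1$.

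For $j=1,\dots,J$ in turn, require $u_{a_j}$ to be within $1$ of the chord of $[a_{j-1},m]$. If $a_j=a_{j-1}$, there is nothing to require. Inductively, $|u_{a_j}-\chi^*(a_j)|\le j$.

By Lemma 10, the block used at step $j$ is $(R'+2j)$-good. By (8), all these requirements, together with their mirror images on the right, hold with probability at least
$$
\exp\Big\{-C\sum_{j\ge1}(R'+2j)2^{-j/3}h^{1/3}\Big\}\ge e^{-CR'h^{1/3}}.
$$

On this event, $(u_{m-1}+u_{m+1})/2$ is within $J+2|w|h^{-1/3}$ of $u_m$, and the block $[m-1,m+1]$ is $(R'+2J)$-good. Apply (8) to that block and use $J^2\le Ch^{1/3}$. ∎

## 6. Proof of the relaxation bound

Let $B$ be an $R$-good block of level $k<p$ with chord $\chi$, where $R\ge R_0$. Consider a block $B'$ of generation $j\ge1$ in $B$. Let $\rho h_k^{2/3}$ be the larger distance of its boundary values from $\chi$, and put
$$
R(B')=R+j+\lg(1+\rho).
$$
Then $B'$ is $R(B')$-good by Lemma 10. Call $B'$ *bent* if its displacement exceeds $T\sqrt{R(B')}$ in absolute value.

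We first show that a configuration with no bent block stays near the chord. Let $N_j$ be the maximum of $|u_i-\chi(i)|/h_k^{2/3}$ over $G_{k+j}\cap B$.

The linear interpolation of $u-\chi$ on this grid has at most $2^{j+1}$ corners. At a corner with displacement $w$, its slope changes by at most $4|w|h_{k+j}^{-1/3}$. The Dirichlet Green function of $B$ is at most $h_k/2$. Hence $N_j\le4^{j+1}\max|w|$. If no block of generation $j$ is bent, we obtain
$$
N_j\le4^{j+1}T\sqrt{R+j+\lg(1+N_j)},\qquad\text{and therefore}\qquad1+N_j\le8^jR.\tag{10}
$$
For the last step, use $\lg(1+N)\le3N^{2/3}$ to get $N_j\le8^j\max\{8T\sqrt R,(16T)^{3/2}\}$, and take $R_0$ large.

Set $R_j=R+4j+3+\lg R$. For $1\le J\le p-k$, let $K_J\ge1$ bound the Poincaré constants of all blocks of generations $j\ge J$ with $R_j$-good boundary values.

**Lemma 13 (Bent configurations).** *For every $g\in L^2(Q_B)$,*
$$
Q_B[g^2;\text{some block of generation}\ge J\text{ is bent}]\le4(p-k)K_J\,\mathcal E_B(g)+\epsilon\,Q_B[g^2],
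$$
*where $\epsilon=\sum_{j=1}^{p-k}2^{j+2}\,2^{-10(R+j)h_{k+j}^{1/3}}\le1/2$.*

*Proof.* For $B'$ of generation $j\ge J$, let $S(B')$ be the event that $B'$ is bent and that either $B'$ has level $p$ or $R(B')\le R_j$.

Suppose that some block of generation at least $J$ is bent, and take a bent block $B'$ of largest generation $j$. Either it has level $p$, or (10) applies at generation $j+1$ and gives $R(B')\le R_j$. In both cases $S(B')$ occurs.

On $S(B')$, the Poincaré constant of $B'$ is at most $K_J$. Indeed, a block of level $p$ has one interior site, so its constant is $1$ for all boundary values.

Let $P'$ be conditional expectation given the coordinates outside the interior of $B'$. By (9),
$$
\begin{aligned}
Q_B[g^2;S(B')]&\le2Q_B[(g-P'g)^2;S(B')]+2Q_B\big[(P'g)^2\,P'\mathbf 1_{S(B')}\big]\\
&\le2K_J\sum_{i\text{ interior to }B'}Q_B[(g-P_ig)^2]+2\cdot2^{-10(R+j)h_{k+j}^{1/3}}Q_B[g^2].
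\end{aligned}
$$
Sum over $B'$. Generation $j$ has at most $2^{j+1}$ blocks, and each site is interior to at most two of them. ∎

We will use one elementary inequality. For an interval $I$ of length at least $1$,
$$
\int_I(v-v_I)^2\le C|I|^2\iint_{z,z'\in I,\ |z-z'|\le1}(v(z)-v(z'))^2\,dz\,dz',\tag{11}
$$
where $v_I$ is the average of $v$. To prove it, divide $I$ into equal pieces of length between $1/4$ and $1/2$, join any two points through uniform points of the intervening pieces, and apply the Cauchy–Schwarz inequality.

**Proposition 14.** *For $R\ge R_0$, every $R$-good block of level $k$ has Poincaré constant at most $\exp(C_1Rh_k^{1/3})$.*

*Proof.* We use downward induction on $k$. For $k=p$, the constant is $1$. Let $k<p$ and $h=h_k$. Below, the constants $C$ do not depend on $C_1$.

If $R_0$ is large, then $R_j2^{-j/3}\le0.9R$ for all $j\ge1$. By induction we may take
$$
K_1=\exp(0.9\,C_1Rh^{1/3}).
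$$
Let $I$ be the interval of values of $u_m$ for which $|w|\le32T\sqrt R$. If no block of generation $1$ is bent, then $u_m\in I$ by (10). Lemma 13 therefore gives
$$
Q_B[g^2]\le8(\lg h)K_1\mathcal E_B(g)+2Q_B[g^2;u_m\in I].\tag{12}
$$

Put $v(z)=Q_B[g\mid u_m=z]$, and subtract a constant from $g$ so that $v_I=0$. Given $u_m\in I$, the two cells of $B$ are independent. Each either has no interior site or is an $R_1$-good block of generation $1$. Tensorisation of variance gives
$$
Q_B[(g-v(u_m))^2;u_m\in I]\le K_1\mathcal E_B(g).\tag{13}
$$

Let $u'=u^{(m)}$. Comparing $v(u_m)$ with $v(u_m')$ through $g(u)$ and $g(u')$, we get
$$
\mathbb E\big[(v(u_m)-v(u_m'))^2;\ u_m,u_m'\in I\big]\le6K_1\mathcal E_B(g)+6\mathcal E_B(g).\tag{14}
$$

By (8) and Lemma 12, the joint density of $(u_m,u_m')$ is at least $e^{-CRh^{1/3}}$ at pairs in $I$ within distance $1$ of each other. Also, both $|I|$ and the density of $u_m$ are at most $e^{CRh^{1/3}}$. Thus (11) and (14) yield
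$$
Q_B[v(u_m)^2;u_m\in I]\le K_1e^{CRh^{1/3}}\mathcal E_B(g).
$$

Combining this with (12) and (13) bounds the Poincaré constant by $\exp\{(0.9C_1+C)Rh^{1/3}\}$. Choosing $C_1\ge10C$ closes the induction. ∎

Theorem 4 follows from Proposition 14 and Lemma 9, since $h_1\le n$.

## 7. Reduction to the skeleton

*Proof of Proposition 7.* Take $k\ge R$, and note that $h_1^{2/3}\le\sigma\le2h_1^{2/3}$ and $h_k^{1/3}\le C2^{-k/3}\beta$. Lemma 10 gives the following fact, which we use repeatedly: for $j\ge k$, a block of level $j$ or $j+1$ with boundary values in $[-2^{8k}\sigma,2^{8k}\sigma]$ is $11j$-good. Factors polynomial in $n$ are absorbed by increasing $C_2$.

(i) Apply Lemma 13 to $B=[0,n]$ with $J=k-1$. If no block of generation $J$ is bent, then (10) gives $|\mathbf x|_\infty\le8^{k-1}R\le2^{4k}$. By Proposition 14, we may take $K_J\le\exp(Ck2^{-k/3}\beta)$. Finally, $\epsilon\to0$ as $n\to\infty$, by dominated convergence.

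(ii) Given $\mathbf x\in\mathcal K^+$, the cells of level $k$ are independent $11k$-good blocks. Apply Proposition 14 and tensorisation of variance.

(iii) Let $\mathbf x'$ be the skeleton after one of its coordinates has been resampled. As in (14),
$$
\mathbb E\big[(\bar g(\mathbf x)-\bar g(\mathbf x'))^2;\ \mathbf x,\mathbf x'\in\mathcal K^+\big]\le e^{Ck2^{-k/3}\beta}\mathcal E(g).
$$

The block of level $k$ centred at that coordinate is $11k$-good, and its displacement satisfies $|w|\le2^{8k+2}$. In particular, $w^2h_k^{-2/3}\to0$. By (2) and Lemma 12, moves within $\mathcal C$ of size at most $1/\sigma$ have joint density at least
$$
\exp\{-\beta(\max_{\mathcal C}V+Ck2^{-k/3})\}.
$$
Apply (11) in each unscaled coordinate, and tensorise the variance under Lebesgue measure on $\mathcal C$.

(iv) Reveal the centres of the cells of levels $j=k,k+1,\dots$ in turn. As long as all values seen are bounded by $2^{8k}\sigma$, (9) shows that a given displacement exceeds $T\sqrt{11j}$ with probability at most $2^{-10jh_{j+1}^{1/3}}$. There are at most $2^j$ cells of level $j$, so the sum of these probabilities tends to zero.If no displacement exceeds its threshold, the rescaled deviation from the interpolated skeleton is at most
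$$
C\sum_{j\ge k}\sqrt j\,2^{-2j/3}\le\eta_k .
$$
For large $k$, this also maintains the required bound on the values.

(v) Let $Q^0$ be the Gaussian bridge with the same boundary values. The centred free energy of the whole line is $O(\beta)$. Applying (1) to the unit cells therefore gives
$$
dQ/dQ^0\le\exp\{Cn\lg(n(1+|u|_\infty))\}.
$$
By the Cauchy–Schwarz inequality, $Q(S)\le e^{Cn\log n}Q^0(S)^{1/2}$ for every event $S$.

Under $Q^0$, the variable $u_i-(u_{i-1}+u_{i+1})/2$ is a centred Gaussian of variance $1/2$. For fixed $\delta>0$, it follows that
$$
\mathbb P\big(|u_i-u_i^{(i)}|>\delta\sigma\big)\le\exp\{Cn\log n-c\delta^2n^{4/3}\}.
$$

Now $\mathcal E(\mathbf 1_W)$ is the sum, over the skeleton coordinates, of $\mathbb P(\mathbf x\in W,\ \mathbf x'\notin W)$. Apart from the negligible jumps just estimated, this event requires $\mathbf x$ to be within $\delta$ of $\partial W$. Apply (2) to that neighbourhood and to $W$, and let $\delta\downarrow0$.

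The proofs of (iv) and (v) apply unchanged with boundary values $a\sigma$.

(vi) With probability $1-o(1)$, by time $n$ every site has been updated, and there have been at most $2n^2$ updates. Condition on such a sequence of update sites.

While all values are bounded by $3n^3$, every block of level $p$ is $C\lg n$-good. By (8), each update then has density at most $n^C$. It also lies within $n$ of the average of its neighbours, except with probability at most $e^{-n}$. Hence all values remain bounded by $3n^3$ with probability $1-o(1)$.

Restrict to this event. The final coordinates are the outputs of the last update at each site. Successive conditioning bounds their joint Lebesgue density by $n^{Cn}$. On $[-3n^3,3n^3]^{n-1}$, the density of $Q$ is at least $\exp(-Cn^7)$ by (1). The ratio, after normalisation, is at most $\exp(n^8)$ for large $n$. ∎

## Appendix A. Auxiliary results

These are the external results used in the proofs.

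**(I1) The stochastic heat equation** [AJRS22]. The field $Z$ is continuous and positive, and it satisfies the Chapman–Kolmogorov equation. For $x\le x'$ and $y\le y'$,
$$
Z(a,x;b,y)Z(a,x';b,y')\ge Z(a,x;b,y')Z(a,x';b,y).
$$
The law of $(x,y)\mapsto F(a,x;b,y)$ depends only on $b-a$. It is invariant under translations of $\mathbb R^2$ and under exchange of $x$ and $y$.

**(I2) Tails** [CG20a, CG20b], [CGH21, Theorem 1.3]. For $\ell\ge1$ and $r>0$,
$$
\mathbb P\Big(\sup_{0\le y\le\ell^{2/3}}|F(0,0;\ell,y)|>r\ell^{1/3}\Big)\le Ce^{-cr}.
$$

**(I3) Static convergence** [Wu23]. The field $\mathcal L_n$ converges in law to $\mathcal L$, locally uniformly.

**(I4) The directed landscape** [DOV22]; see also [DSV22, Section 2]. The landscape satisfies the metric composition law and $1{:}2{:}3$ scaling, and it is independent over disjoint slabs. Geodesics exist between all pairs of points, and are almost surely unique for a fixed pair. The sheet $\mathcal L(0,x;1,y)+(x-y)^2$ is stationary on $\mathbb R^2$, and its increments over distance $\delta$ are sub-Gaussian on the scale $\sqrt\delta$. For a finite random $C$, all $0\le t<t'\le1$ and all $x,y$,
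$$
\Big|\mathcal L(t,x;t',y)+\frac{(x-y)^2}{t'-t}\Big|\le C\log^2(2+|x|+|y|).
$$

**(I5) Brownian comparison** [CH14, CHH23], in the forms recorded in [DSV22, Section 2]. On a compact interval, the increments of $\mathcal L(0,0;1,\cdot)$ have an $L^2$ density with respect to Brownian motion of variance $2$. The same holds in the other spatial variable. The drop of a standard Brownian motion on a compact interval from its maximum, seen from the maximiser, is absolutely continuous with respect to a two-sided Bessel-3 process on the corresponding random interval.

**(I6) Coalescence** [DSV22, Lemma 3.3]. Almost surely, the following holds whenever there is a unique geodesic $\gamma$ between two points. Geodesics whose endpoints converge to these points agree with $\gamma$ on intervals whose endpoints converge to the first and last rows of $\gamma$.

**(I7) The local limit along a geodesic** [DSV22, Theorem 1.1]. Let $h\to0$, with $t=t_h$ bounded away from $0$ and $1$. Centre the slab $[t,t+h]$ at the maximiser of $\mathcal L(0,0;t,\cdot)+\mathcal L(t+h,\cdot\,;1,0)$, which is independent of the slab, and rescale it to unit size. The rescaled slab and the rescaled portion of $\Gamma$ converge jointly in law. The limit is a directed landscape on $[0,1]$, together with its almost surely unique optimal path between two random boundary profiles. In particular, this path is the unique geodesic between its endpoints.
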